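\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Nr}{\mathrm{Nr}}
\newcommand{\ab}{^{\mathrm{ab}}}
\newcommand{\sB}{\mathsf{B}}
\begin{document}

\title{{\bf A converse to the main theorem of complex multiplication (and Hilbert irreducibility at singular moduli)}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An algebraic function of $j(z)$ which takes values in abelian extensions of the corresponding imaginary quadratic fields, at infinitely many singular moduli, is shown to be a modular function for a congruence subgroup. More precisely, a polynomial over the field of all modular functions keeps its Galois group, over the maximal abelian extension of the quadratic field, at all but finitely many singular moduli. The result is unconditional, and both the quadratic field and the conductor may vary freely. As applications, it is proved that the known solutions of the cubic and quartic Fermat equations in class fields have no analogue in degree $n \ge 22$, that the class equations $H_D(R(x))$ are almost always irreducible, and that Heegner points are almost never divisible by a given large prime over $K\ab$.
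\end{abstract}

\section{Introduction.}

Morton [15] solved the cubic Fermat equation $27X^3+27Y^3=X^3Y^3$ in the ring class field of every discriminant $-d \equiv 1$ (mod $3$). His solution $(\alpha,\beta)$ comes from the value $\alpha=\mathfrak{f}(w)$ of the function
$$\mathfrak{f}(z)=3+\left(\frac{\eta(z/9)}{\eta(z)}\right)^3$$
at a suitable quadratic irrationality $w$ of discriminant $-d$. He also showed that $\alpha-3$ is always a cube in the same field, so that the solution lifts to a curve of genus $19$. Lynch and Morton [14] treated the quartic Fermat equation. Like Weber's class invariants and Heegner's points, these constructions reflect the main theorem of complex multiplication: a modular function of level $M$, with cyclotomic Fourier coefficients, takes values in the maximal abelian extension $K\ab$ of an imaginary quadratic field $K$ at arguments in $K$. \medskip

How far does this phenomenon extend? One may ask whether other Fermat curves have such points, whether $\alpha-a$ is a perfect power for other values of $a$, or whether functions for noncongruence subgroups can yield class fields. In this paper we determine all the curves for which the phenomenon occurs. \medskip

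Recall that a {\it singular modulus} is a number $j_0=j(\tau)$, where $\tau$ is an imaginary quadratic point of the upper half-plane $\mathbb{H}$. We always write $K=\Q(\tau)$ for its quadratic field, $D=d_Kf^2$ for its discriminant, and $h(D)$ for the class number. Number fields are subfields of $\mathbb{C}$. We let $\M$ be the field of all modular functions for congruence subgroups whose Fourier coefficients are algebraic. \bigskip

\noindent {\bf Theorem 1.} {\it Let $C$ be a geometrically irreducible curve over a number field $k$, and let $J \in k(C)$ be non-constant. Suppose there are infinitely many points $P$ of $C$ for which $J(P)$ is a singular modulus and $P$ is rational over $(kK)\ab$, where $K$ is the quadratic field of $J(P)$. Then there is a birational map from $C$ to the modular curve $X_\Gamma$ of a congruence subgroup $\Gamma \subseteq \mathrm{SL}_2(\Z)$, under which $J$ corresponds to $j$.} \bigskip

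\noindent {\bf Corollary.} {\it Let $g(z)$ be meromorphic on a connected open subset of $\mathbb{H}$ and algebraic over $\mathbb{C}(j)$. If $g(\tau) \in \Q(\tau)\ab$ for imaginary quadratic points $\tau$ in infinitely many $\mathrm{SL}_2(\Z)$-orbits, then $g \in \M$.} \bigskip

In particular, a generator of the function field of a noncongruence modular curve takes abelian values at only finitely many of the points lying over singular moduli. Theorem 1 has the following stronger form. \bigskip

\noindent {\bf Theorem 2.} {\it Let $P(z,Y) \in \M[Y]$ be monic and separable, with Galois group $G$ over $\M$. There is a number field $k_0$ such that the following holds for every number field $k \supseteq k_0$. For all imaginary quadratic $\tau$ outside finitely many $\mathrm{SL}_2(\Z)$-orbits, the Galois group of $P(\tau,Y)$ over $(kK)\ab$ is $G$, as a permutation group on the roots. In particular, if $P$ is irreducible over $\M$, then $P(\tau,Y)$ is irreducible over $(kK)\ab$ for these $\tau$.} \bigskip

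The closest earlier result known to us is the cyclotomic irreducibility theorem of Dvornicich and Zannier [9], developed further in [21]. It says that if $F(X^m,Y)$ is irreducible over the cyclotomic closure $k^c$ of $k$ for all $m \ge 1$, then $F(\zeta,Y)$ is irreducible over $k^c$ for all but finitely many roots of unity $\zeta$. Theorem 2 is the modular counterpart. The proof in [9] uses Loxton's theorem on cyclotomic integers of bounded house. That approach is not available here, because singular moduli have unbounded height and the field $K$ varies. \medskip

For the Fermat curves we obtain the following answers. \bigskip

\noindent {\bf Theorem 3.} {\it a) Let $n \ge 22$, and let $J$ be any non-constant function on the curve $X^n+Y^n=1$, defined over a number field $k$. Only finitely many points $P$ of this curve are such that $J(P)$ is a singular modulus and $P$ is rational over $(kK)\ab$. \smallskip

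b) The equation $X^n+Y^n=1$ has a solution in $K\ab$ with $X^n=\lambda(\tau)$, for infinitely many singular values $\lambda(\tau)$ of Legendre's function, if and only if $n \mid 8$. \smallskip

c) Let $a \in \Q$ and $n \ge 2$. Morton's number $\alpha-a$ is an $n$-th power in $K\ab$ for infinitely many $d$ if and only if $a=n=3$.} \bigskip

Applications to class equations and to Heegner points are given in Section 6. \medskip

The proof has three parts. In Section 2 we show that the translates $g((z+b)/n)$ of a non-modular algebraic function are independent over $\M$. This uses the unbounded denominators theorem of Calegari, Dimitrov and Tang [4], whose proof also makes use of independent translates. \medskip

In Section 3 we treat singular moduli for which some fixed primes split in $K$. The starting point is Morton's $3$-adic algebraic function $T(z)$, which lifts Frobenius at the numbers $\alpha$. His expansion [15, (4.6)] shows that $T(z)$ is congruent modulo $3^m$ to a Laurent polynomial of degree $O(m)$. We prove a substitute for this expansion on any cover of the $j$-line, and use it to construct an auxiliary polynomial which vanishes at more conjugates than its degree allows. The use of Frobenius congruences against heights goes back to Dobrowolski [7] and to Amoroso and Dvornicich [2]. The comparison of Galois conjugates with Hecke translates at split primes is due to Edixhoven [10]. \medskip

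In Sections 4 and 5 we use the split case to produce supersingular points with prescribed Frobenius elements, and we combine this with Duke's theorem to handle the remaining singular moduli. This part is modelled on the use of supersingular reduction by Cornut [5] and Vatsal [19], and on Ihara's theorem [12] about unramified covers in which the supersingular points split. \medskip

Our results are ineffective, since Siegel's theorem is used. We also leave open the natural extension to several variables: if a finite cover of $Y(1)^n$ has a Zariski dense set of abelian points lying over special points, must it be a congruence cover?

\section{Translates of an algebraic function of $j$.}

Let $\mathcal{F}_M$ be the field of modular functions of level $M$ with Fourier coefficients in $\Q(\zeta_M)$. It is generated by $j$ and the Fricke functions of level $M$, and it is normal over $\Q(j)$ with group $\mathrm{GL}_2(\Z/M)/\pm 1$ (see [13, Ch. 6]). The field $\M$ is the compositum of $\Qb$ and all the $\mathcal{F}_M$, so it is also normal over $\Q(j)$. We shall use the following result. \bigskip

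\noindent {\bf Theorem A.} ([4, Thm. 1.0.1]) {\it Let $g$ be holomorphic on $\mathbb{H}$, modular of integral weight for a subgroup of finite index in $\mathrm{SL}_2(\Z)$, and meromorphic at the cusps. If the expansion of $g$ lies in $\Z[[q^{1/w}]]$ for some $w \ge 1$, where $q=e^{2\pi i z}$, then $g$ is modular for a congruence subgroup.} \bigskip

We regard $\M$ as a subfield of the algebraically closed field $\mathcal{P}=\bigcup_w \Qb((q^{1/w}))$. For a place $v$ of $\Qb$ and $0<t<1$, let $\mathcal{K}_{v,t} \subset \mathcal{P}$ be the quotient field of the ring of series which converge $v$-adically for $0<|q|_v<t$. These fields decrease as $t$ increases. They all contain $\M$, because the Fricke functions are holomorphic on $\mathbb{H}$, have bounded denominators, and are permuted by conjugation of their coefficients. By the convergence of Puiseux expansions, an element of $\mathcal{P}$ which is algebraic over $\Q(j)$ lies in $\mathcal{K}_{v,t}$ when $t$ is small. \bigskip

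\noindent {\bf Lemma 2.1.} {\it If $g \in \mathcal{P}$ is algebraic over $\Q(j)$ and lies in $\mathcal{K}_{v,t}$ for all $v$ and all $t<1$, then $g \in \M$.} \medskip

\noindent {\it Proof.} After multiplying by a nonzero element of $\Z[j]$, we may assume that $g$ is a root of a monic polynomial over $\Z[j]$. Automorphisms of $\Qb$, applied to coefficients, permute the roots of this polynomial. Hence the coefficients of $g$ lie in a number field $k'$. \medskip

For a large integer $a$, the series $q^ag$ satisfies a monic equation whose coefficients lie in $\Z[[q]]$ and converge for $|q|_v<1$ at every $v$. A meromorphic function on a disc which is integral over the ring of analytic functions has no poles. So $q^ag$ converges for $|q|_v<1$. If $v$ is non-archimedean, the equation bounds the Gauss norm of $q^ag$ by $1$ at every radius $t<1$. Thus the coefficients of $g$ are algebraic integers. \medskip

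Taking $v$ archimedean shows that every conjugate $g^\sigma$ is holomorphic on $\mathbb{H}$. Being a root of a monic polynomial over $\Z[j]$, it is invariant under a subgroup of finite index in $\mathrm{SL}_2(\Z)$ and meromorphic at the cusps. If $\omega$ is an integer of $k'$, then $\mathrm{Tr}_{k'/\Q}(\omega g)$ has the same properties, and its coefficients lie in $\Z$. Applying Theorem A to its product with a power of $\eta^{24}$, we find that it lies in $\M$. Finally, $g$ is a linear combination of such traces. $\square$ \bigskip

For integers $n \ge 1$ and $b$, the substitution $z \mapsto (z+b)/n$ defines the automorphism $T_{n,b}: q^r \mapsto e^{2\pi i rb/n}q^{r/n}$ of $\mathcal{P}/\Qb$. We have
$$T_{n,b}\M=\M, \qquad T_{n,b}\mathcal{K}_{v,t}=\mathcal{K}_{v,t^n}. \eqno{(2.1)}$$

\noindent {\bf Proposition 2.2.} {\it Let $\mathcal{N} \subset \mathcal{P}$ be a finite normal extension of $\M$. There is a constant $c$ with the following property. If $n_1, \dots, n_s$ are distinct positive integers having no prime factor $\le c$, and $b_1, \dots, b_s \in \Z$, then the fields $\mathcal{N}_i=T_{n_i,b_i}\mathcal{N}$ are linearly disjoint over $\M$.} \medskip

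\noindent {\it Proof.} Put $G=\Gal(\mathcal{N}/\M)$ and $G(v,t)=\Gal(\mathcal{N}\mathcal{K}_{v,t}/\mathcal{K}_{v,t}) \subseteq G$. These subgroups increase with $t$ and are trivial for small $t$. Let $G(v)$ be their common value for $t$ near $1$. By Lemma 2.1 the groups $G(v)$ generate $G$; choose a finite set $V$ of places which suffices for this. \medskip

Call $t$ a {\it jump} for $v$ if $G(v,\cdot)$ is not constant near $t$. Each $v$ has finitely many jumps. So we may choose $c$ in such a way that no quotient $\log t/\log t' \neq 1$, with $t$ and $t'$ jumps for some $v \in V$, is a product of integral powers of primes $>c$. \medskip

Define $G_i$, $G_i(v,t)$ and $G_i(v)$ in the same way for $\mathcal{N}_i$. Define $H \subseteq \prod G_i$ and $H(v,t)$ in the same way for the compositum of the $\mathcal{N}_i$. The group $H(v,t)$ projects onto each $G_i(v,t)$. By (2.1), the jumps of $G_i(v,\cdot)$ are the $n_i$-th powers of the jumps of $G(v,\cdot)$. For $v \in V$, our choice of $c$ makes these $s$ sets of jumps disjoint. \medskip

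Fix $v \in V$. Choose $0<t_0<\dots<t_m<1$ so that all the groups $G_i(v,t_0)$ are trivial, $G_i(v,t_m)=G_i(v)$, and at most one of the groups $G_i(v,\cdot)$ changes from $t_{e-1}$ to $t_e$. For every $i$ and $e$ we have
$$[H(v,t_e):H(v,t_{e-1})] \ge [G_i(v,t_e):G_i(v,t_{e-1})].$$
Multiplying over $e$, with the index $i$ that changes at each step, gives $|H(v,t_m)| \ge \prod_i |G_i(v)|$. Hence $H \supseteq \prod_i G_i(v)$. As $v$ runs over $V$, these products generate $\prod_i G_i$. $\square$

\section{Split primes and the lifting of Frobenius.}

We call $F \in \Z[X,Y]$ {\it non-modular} if it is irreducible, monic of positive degree in $Y$, and $F(j,Y)$ has no root in $\M$. We say that a set $\Sigma$ of singular moduli has {\it property} (H) if, for every non-modular $F$ and every number field $k$, there are only finitely many $j_0 \in \Sigma$ for which $F(j_0,Y)$ has a root in $(kK)\ab$. Our goal is to show that the set of all singular moduli has property (H). The main step is the following. \bigskip

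\noindent {\bf Theorem 3.1.} {\it Let $F$ be non-modular and $k$ a number field. There are constants $\varepsilon>0$ and $c$ such that, for any three distinct primes $p, \ell_1, \ell_2>c$, only finitely many singular moduli $j_0$ satisfy all of the following conditions: \smallskip

a) $p$, $\ell_1$ and $\ell_2$ split in $K$; \smallskip

b) the largest divisor of $f$ composed of these three primes is at most $|D|^\varepsilon$; \smallskip

c) $F(j_0,Y)$ has a root $y$ in $(kK)\ab$.} \bigskip

Let $\kappa=\deg_Y F \ge 2$, and let $\mathfrak{d}(X) \neq 0$ be the discriminant of $F$ with respect to $Y$. Take $c \ge 2$ large enough for Proposition 2.2, applied to the splitting field of $F(j,Y)$ over $\M$, and so that no prime $>c$ divides the polynomial $\mathfrak{d}$. Put
$$\varepsilon=\frac{1}{9(7+50\log_2\kappa)}.$$
Fix the three primes, and assume that $j_0$ satisfies a), b) and c). Throughout the proof, $|D|$ is assumed to be large in terms of $F$, $k$ and the three primes. Put $B=\lfloor |D|^{3\varepsilon} \rfloor$, and let $s=I^2$ be the least square with $2^s \ge B^{24}$. Then
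$$24\log_2 B \le s \le 25 \log_2 B. \eqno{(3.1)}$$

We write $\mathrm{ht}$ for the absolute logarithmic height. For every $\epsilon'>0$ we have
$$h(D) \gg |D|^{1/2-\epsilon'}, \qquad \mathrm{ht}(j_0) \ll |D|^{\epsilon'}. \eqno{(3.2)}$$
The first estimate is Siegel's theorem [18], and the second is a standard consequence. Indeed, the conjugate of $j_0$ belonging to a reduced form with leading coefficient $a$ has $\log^+|j| \ll |D|^{1/2}/a$. The number of such forms is $\ll a^{\epsilon'}\gcd(a,D)^{1/2}$. Summing over $a \le |D|^{1/2}$ and dividing by $h(D)$ gives the claim. Note also that $y$ is an algebraic integer with $\mathrm{ht}(y) \ll 1+\mathrm{ht}(j_0)$. \medskip

We first find many conjugates of $j_0$ which are values of modular functions of small level. Artin symbols are normalized so that prime elements give arithmetic Frobenius elements. \bigskip

\noindent {\bf Lemma 3.2.} {\it Let $\varphi \in \Gal((kK)\ab/kK)$ be the Artin symbol of a local prime element at a prime $\mathfrak{p}$ of $kK$ over $p$. There are a point $\tau$ with $j(\tau)=j_0$, elements $\sigma_0=1, \sigma_1, \dots, \sigma_s$ of the same group, and integers $b_i, b_i'$, such that
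$$\sigma_i j_0=j\left(\frac{\tau+b_i}{n_i}\right), \qquad \varphi\sigma_i j_0=j\left(\frac{\tau+b_i'}{n'n_i}\right), \qquad 0 \le i \le s.$$
Here $n_0=1, n_1, \dots, n_s$ are distinct integers composed of $\ell_1$ and $\ell_2$, and $n'>1$ is a power of $p$. All the products $n'n_i$ divide an integer $N \le |D|^{2\varepsilon+o(1)}$.} \medskip

\noindent {\it Proof.} Write $j_0=j(\mathfrak{a})$, where $\mathfrak{a}$ is an invertible ideal of the order $\mathcal{O}$ of discriminant $D$. Let $\ell$ be one of the three primes, and let $\ell^\nu \,\|\, f$. Then
$$\mathcal{O}_\ell=\mathcal{O} \otimes \Z_\ell=\{(x,x') \in \Z_\ell^2: x \equiv x' \ (\mathrm{mod} \ \ell^\nu)\}.$$
Let $\rho_\ell$ be the Artin symbol of a local prime element at a prime of $kK$ over $\ell$, with $\rho_p=\varphi$. Let $a \le [k:\Q]$ be the degree of that prime. The restriction of $\rho_\ell$ to $K\ab$ is $[t,K]$, where $t$ is an idele supported at $\ell$, of the form $(u\ell^a,1)$ with $u \in \Z_\ell^\times$. \medskip

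By the main theorem of complex multiplication ([13, Ch. 10], [17, Thm. 5.4]), $\rho_\ell^e j(\mathfrak{a})=j(t^{-e}\mathfrak{a})=j(\bar t^{\,e}\mathfrak{a})$. For $e \ge 1$, the element $\xi=\ell^\nu \bar t^{\,e}$ lies in $\mathcal{O}_\ell$ but not in $\ell\mathcal{O}_\ell$. So $\mathcal{O}_\ell/\xi\mathcal{O}_\ell$ is cyclic of order $\ell^{2\nu+ae}$, and it is generated by $1$. \medskip

Let $\sigma_1, \dots, \sigma_s$ be the products $\rho_{\ell_1}^{e_1}\rho_{\ell_2}^{e_2}$ with $1 \le e_1, e_2 \le I$. Choose a positively oriented basis $\{\omega_1,\omega_2\}$ of $\mathfrak{a}$ for which $\omega_2$ generates $\mathfrak{a}$ locally over $\mathcal{O}$ at the three primes, and put $\tau=\omega_1/\omega_2$. Each of the conjugates in question is $j(\mathfrak{b})$, for a sublattice $\mathfrak{b}$ such that $\mathfrak{a}/\mathfrak{b}$ is cyclic and generated by $\omega_2$. If its order is $n$, then $\mathfrak{b}$ has a basis $\{\omega_1+b\omega_2, n\omega_2\}$. This gives the formulas, and the indices $n$ are the products of the local orders found above. The bound for $N$ follows from b) and $I=O(\sqrt{\log|D|})$. $\square$ \bigskip

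Let $\Phi_n(X,Y)$ be the modular polynomial of level $n$, whose total degree is $n^{1+o(1)}$, and let $p^\nu \,\|\, f$. By b), (3.2) and Lemma 3.2,
$$N\deg F, \quad \deg\Phi_n \ (n \mid N), \quad 2[k:\Q]p^\nu, \quad \mathrm{ht}(j_0), \quad \mathrm{ht}(y) \quad \textrm{are all less than} \ B. \eqno{(3.3)}$$
By (3.1), any fixed multiple of $s$ is also less than $B$. \medskip

Define $\alpha=(\alpha_0,\dots,\alpha_{2s})$ and $\alpha'=\varphi\alpha$ by
$$\alpha_0=j_0, \qquad \alpha_i=\sigma_i j_0, \qquad \alpha_{s+i}=\sigma_i y \qquad (1 \le i \le s).$$
Both $\alpha$ and $\alpha'$ are common zeros of the $2s$ integral polynomials
$$\Psi_i=\Phi_{n_i}(X_0,X_i), \qquad \Psi_{s+i}=F(X_i,X_{s+i}) \qquad (1 \le i \le s).$$
The Jacobian matrix of this system with respect to $X_1, \dots, X_{2s}$ is triangular. Its determinant is $\Delta=\prod_{a=1}^{2s} \partial\Psi_a/\partial X_a$. \medskip

The field $L=kK(\alpha)$ is abelian over $kK$. Let $R_L$ be its ring of integers, $\mathfrak{A}$ the product of the primes of $L$ over $\mathfrak{p}$, and $Q$ the norm of $\mathfrak{p}$. Note that $Q \le p^{[k:\Q]}$ is bounded. Since $L/kK$ is abelian, $\varphi$ acts as Frobenius at {\it every} prime over $\mathfrak{p}$. Therefore
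$$u_i=\alpha_i'-\alpha_i^Q \in \mathfrak{A}, \qquad 0 \le i \le 2s. \eqno{(3.4)}$$

\noindent {\bf Lemma 3.3.} {\it The numbers $\mathfrak{d}(\alpha_i)$, for $0 \le i \le s$, and $\Delta(\alpha)$ are prime to $p$. A nonzero element of $\mathfrak{A}^m$ has height at least $m/B$.} \medskip

\noindent {\it Proof.} Let $E$ be an elliptic curve whose invariant is a conjugate of $j_0$. By Deuring's theorem [13, Ch. 13, Thm. 12], its reduction $\bar E$ at a prime over $p$ is ordinary, and $\mathrm{End}(\bar E)$ has discriminant $D_0=D/p^{2\nu}$. We have $|D_0| \ge |D|^{1-2\varepsilon}$. Since $\mathfrak{d}$ has only finitely many roots modulo $p$, the invariant of $\bar E$ is not among them. \medskip

Suppose that $\Phi_{n_i}(j(\bar E),Y)$ had a multiple root. Then there would be cyclic isogenies $\psi, \psi'$ of degree $n_i$ from $\bar E$ to one and the same curve, with different kernels. The endomorphism $\hat\psi'\psi$ would have degree $n_i^2$ and would not lie in $\Z$. This forces $|D_0| \le 4n_i^2 \le 4B^2$, which is false. The first assertion follows. \medskip

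It follows that $L/kK(j_0)$ is unramified over $p$. The ramification index of $p$ in the ring class field $K(j_0)$ is at most $p^\nu$, so the same is true of the ramification index of $\mathfrak{p}$ in $L/kK$. Hence the absolute norm of $\mathfrak{A}$ is at least $p^{[L:kK]/p^\nu}$. A nonzero element of $\mathfrak{A}^m$ therefore has height at least $m\log p/(2[k:\Q]p^\nu) \ge m/B$. $\square$ \bigskip

We now view $\alpha$ and $\alpha'$ as values of holomorphic germs $A=(A_0,\dots,A_{2s})$ and $A'$ at $z=\tau$. For $0 \le i \le s$ put
$$A_i(z)=j\left(\frac{z+b_i}{n_i}\right), \qquad A_i'(z)=j\left(\frac{z+b_i'}{n'n_i}\right).$$
For $1 \le i \le s$, let $A_{s+i}$ and $A_{s+i}'$ be the roots of $F(A_i,Y)$ and $F(A_i',Y)$ whose values at $\tau$ are $\alpha_{s+i}$ and $\alpha_{s+i}'$. These germs exist because the values are simple roots. Put
$$r=[\Q(A):\Q(j)], \qquad r'=[\Q(A,A'):\Q(j)].$$
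Say that a function has {\it size} $\le T$ if it is integral over $\Q[j]$ and, at each place over $j=\infty$, the order of its pole is at most $T$ times that of $j$. A root of $\Phi_n(j,Y)$ has size $\le n$. So by (3.3) all the $A_i$ and $A_i'$ have size $\le B$. \bigskip

\noindent {\bf Lemma 3.4.} {\it a) We have $2^s r \le r' \le B^4\kappa^{2s}$. \smallskip

b) For a positive integer $T$, the additive group generated by the monomials of degree $\le T$ in $\alpha$ can be generated by $(TB+1)r$ elements.} \medskip

\noindent {\it Proof.} a) The $A_i$ and $A_i'$ with $i \le s$ lie in $\mathcal{F}_N$, whose degree over $\Q(j)$ is at most $N^4$. This gives the upper bound. For the lower bound, embed $\M(A,A')$ in $\mathcal{P}$ over $\M$. The $2s$ functions $A_{s+i}$ and $A_{s+i}'$ do not lie in $\M$. By Proposition 2.2 they lie in linearly disjoint extensions of $\M$, since the integers $n_i$ and $n'n_i$ are all distinct. So no $A_{s+i}'$ lies in the field generated by $\M$ and the others. Adjoining $A_{s+1}', \dots, A_{2s}'$ to $\Q(A)$ one at a time thus at least doubles the degree at each step. \medskip

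b) The monomials of degree $\le T$ in $A$ lie in the Riemann--Roch space of $TB$ times the pole divisor of $j$ in the field $\Q(A)$. This space has dimension at most $(TB+1)r$ over $\Q$. So these monomials generate a free abelian group of rank at most $(TB+1)r$. Now evaluate at $\tau$. $\square$ \bigskip

The next lemma takes the place of the series for Morton's function $T(z)$. It says that polynomials in $\alpha$ and $\alpha'$ take few values modulo a high power of $\mathfrak{A}$. The bound involves $r$, and not the much larger number $r'$. \bigskip

\noindent {\bf Lemma 3.5.} {\it Let $m=B^5$. As $P$ runs over the integral polynomials of total degree $\le B^2$, the numbers $P(\alpha,\alpha')$ lie in fewer than $2^{B^{24}r}$ residue classes modulo $\mathfrak{A}^m$.} \medskip

\noindent {\it Proof.} Write $\alpha^Q=(\alpha_0^Q,\dots,\alpha_{2s}^Q)$ and $\delta=\Delta(\alpha^Q)$. Since $\delta \equiv \Delta(\alpha)^Q$ (mod $p$), the number $\delta$ is a unit modulo $\mathfrak{A}^m$. We have $\Psi_a(X^Q)=\Psi_a(X)^Q+pH_a(X)$, where $H_a$ is an integral polynomial of degree $\le QB$. Hence $\Psi_a(\alpha^Q)=pH_a(\alpha)$. \medskip

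Expand the equations $\Psi_a(\alpha^Q+u)=0$ in powers of $u=(u_0,\dots,u_{2s})$, and apply Cramer's rule to the terms which are linear in $u_1, \dots, u_{2s}$. We obtain
$$\delta u_b=\lambda_b\, p+\mu_b\, u_0+(\textrm{terms of degree} \ge 2 \ \textrm{in} \ u), \qquad 1 \le b \le 2s. \eqno{(3.5)}$$
Here $\delta$, $\lambda_b$, $\mu_b$ and the coefficients of the higher terms are integral polynomials in $\alpha$ of degree at most $2sQB \le B^2$. \medskip

Let $W(T,i)$ be the additive group generated by the products $\pi\pi'$, where $\pi$ is a monomial of degree $\le T$ in $\alpha$, and $\pi'$ is of one of two kinds:
\begin{itemize}
\item a monomial of any degree in $p$ and $u_0$; or
\item a monomial of degree $\ge i$ in $p, u_0, \dots, u_{2s}$.
\end{itemize}
We claim that
$$\delta^i\, W(T,i) \subseteq W(T+iB^2,\, i+1). \eqno{(3.6)}$$
This is clear for all generators except those in which $\pi'$ is of the second kind and has degree exactly $i$. In that case, multiply each of the $i$ factors of $\pi'$ by $\delta$ and use (3.5). Each factor becomes a linear form in $p$ and $u_0$, plus terms of degree $\ge 2$ in $u$. Every term of the product either involves only $p$ and $u_0$, or has degree $\ge i+1$. This proves (3.6). \medskip

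Substituting $\alpha'=\alpha^Q+u$ shows that $P(\alpha,\alpha') \in W(B^3,1)$. Applying (3.6) for $i=1, \dots, m-1$ gives
$$\delta^{m(m-1)/2}P(\alpha,\alpha') \in W(B^{12},m).$$
By (3.4), monomials of degree $\ge m$ in $p$ and $u$ lie in $\mathfrak{A}^m$. So the image of $W(B^{12},m)$ in $R_L/\mathfrak{A}^m$ is generated by the elements $\pi u_0^e$, with $\deg\pi \le B^{12}$ and $0 \le e<m$. By Lemma 3.4b) it has a set of $m(B^{13}+1)r$ generators. It is killed by $p^m$, so its order is at most $p^{m^2(B^{13}+1)r}<2^{B^{24}r}$. Since $\delta$ is a unit, the lemma follows. $\square$ \bigskip

\noindent {\it Proof of Theorem 3.1.} Each of the $4s+1$ functions $A_1, \dots, A_{2s}, A_0', \dots, A_{2s}'$ has degree $<B$ over the field generated by $j$ and its predecessors. Hence $\Q(A,A')/\Q(j)$ has a basis $\pi_1, \dots, \pi_{r'}$ consisting of monomials in these functions with all exponents $<B$. These monomials have total degree $\le B^2$. \medskip

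By Lemma 3.4a) and (3.1) we have $r' \ge B^{24}r$. So by Lemma 3.5, two of the $2^{r'}$ sums of subsets of this basis have values at $\tau$ which are congruent modulo $\mathfrak{A}^m$, where $m=B^5$. Their difference is a function
$$g=\sum_i c_i\pi_i \neq 0, \qquad c_i \in \{0,\pm 1\}, \qquad g(\tau) \in \mathfrak{A}^m.$$
The coordinates of $\alpha$ and $\alpha'$ are conjugates of $j_0$ or $y$, so they have height $<B$. Therefore
$$\mathrm{ht}(g(\tau)) \le \log r'+(4s+1)B^2<B^4=m/B.$$
By Lemma 3.3, this forces $g(\tau)=0$. \medskip

The function $g$ has size $\le B^3$. Its norm from $\Q(A,A')$ to $\Q(j)$ is thus a nonzero polynomial in $j$ of degree at most $B^3r'$. This norm is a multiple of $g$ in the ring $\Q[j,g]$, so it vanishes at $j_0$. Since $j_0$ has degree $h(D)$ over $\Q$, we get
$$h(D) \le B^3r' \le B^7\kappa^{2s} \le B^{7+50\log_2\kappa} \le |D|^{1/3}.$$
This contradicts (3.2) for large $|D|$. $\square$ \bigskip

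\noindent {\bf Corollary 3.6.} {\it Let $\Sigma$ be a set of singular moduli. Suppose there are infinitely many primes, each of which splits in $K$ for all but finitely many $j_0 \in \Sigma$. Then $\Sigma$ has property {\rm (H)}. In particular, this holds for the set of singular moduli belonging to one field $K$.} \medskip

\noindent {\it Proof.} Given $F$ and $k$, choose more than $1/(2\varepsilon)$ disjoint triples of such primes, all larger than $c$. Since $f \le |D|^{1/2}$, every $j_0$ satisfies condition b) of Theorem 3.1 for at least one of these triples. $\square$

\section{Galois groups of the fibres.}

Let $P(z,Y) \in \M[Y]$ be monic and separable, with Galois group $G$ over $\M$. Choose $M \ge 3$ and a number field $k_0 \ni \zeta_M$ so that $P$ has coefficients in $k_0\mathcal{F}_M$ and has Galois group $G$ over this field. Let $k \supseteq k_0$. Then $k\mathcal{F}_M$ is the function field of the geometrically connected modular curve $Y(M)$ over $k$. The splitting field of $P$ over $k\mathcal{F}_M$ meets $\M$ exactly in $k\mathcal{F}_M$. It is the function field of a Galois cover $\mathcal{X}$ of $Y(M)$ with group $G$, which acts by automorphisms defined over $k$. \medskip

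Remove the points over finitely many values of $j$, so that the cover is \'etale and the roots of $P$ are regular functions on $\mathcal{X}$ with distinct values. A point $y \in Y(M)$ over a singular modulus is rational over $(kK)\ab$. For $x \in \mathcal{X}(\Qb)$ over $y$, put
$$G_x=\{g \in G: \ gx=\sigma x \ \textrm{for some} \ \sigma \in \Gal(\Qb/(kK)\ab)\}.$$
This is a subgroup of $G$. If $y$ is the image of $\tau$, then evaluating the roots of $P$ at $x$ identifies $G_x$ with the Galois group of $P(\tau,Y)$ over $(kK)\ab$. The splitting field of $P(\tau,Y)$ over $(kK)\ab$ is the field of definition of $x$ over $(kK)\ab$. \bigskip

\noindent {\bf Lemma 4.1.} {\it If $\Sigma$ has property {\rm (H)}, then $G_x=G$ for all but finitely many of the points $x$ lying over $\Sigma$.} \medskip

\noindent {\it Proof.} For each proper subgroup $H \subset G$, choose $\theta_H \in k(\mathcal{X})$ which is fixed by $H$, is integral over $\Z[j]$, and does not lie in $k\mathcal{F}_M$. Then $\theta_H \notin \M$. Since $\M$ is normal over $\Q(j)$, the minimal polynomial $F_H$ of $\theta_H$ over $\Q(j)$ is non-modular. If $x$ lies over $j_0$ and $G_x=H$, then $\theta_H(x)$ is a root of $F_H(j_0,Y)$ in $(kK)\ab$. This happens for only finitely many $j_0 \in \Sigma$. $\square$

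\section{Non-split primes and supersingular points.}

In this section $F$ is a non-modular polynomial with discriminant $\mathfrak{d}$. We use the notation of Section 4 for $P=F(j,Y)$, and we take $k$ to be normal over $\Q$. Let $\mathcal{Y}$ be the open subscheme of the moduli scheme $Y(M)$ over $R_k[1/M]$ on which $\mathfrak{d}(j)$ is invertible. We now let $\mathcal{X}$ be its normalization in the splitting field of $F(j,Y)$. Then $\mathcal{X} \to \mathcal{Y}$ is finite \'etale with group $G$. Let $\mathfrak{P} \nmid M$ be a prime of $\Qb$. A point of $\mathcal{X}(\Qb)$ over a singular modulus $j_0$ is $\mathfrak{P}$-integral exactly when $\mathfrak{d}(j_0)$ is a $\mathfrak{P}$-unit. \medskip

We shall use the following consequence of the main theorem of complex multiplication. \bigskip

\noindent {\bf Lemma 5.1.} {\it Suppose that $\sigma \in \Gal(\Qb/kK)$ restricts to $[u,K]$ on $K\ab$, where $u \in \hat\Z^\times$ and $u \equiv 1$ {\rm (mod $M$)}. Then $\sigma$ fixes every point of $Y(M)$ with complex multiplication by an order of $K$.} \medskip

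\noindent {\it Proof.} Multiplication by $u^{-1}$ fixes every lattice in $K$ and every $M$-division point. $\square$ \bigskip

We first use the split case to show that every element of $G$ occurs as a Frobenius element at a supersingular point. \bigskip

\noindent {\bf Proposition 5.2.} {\it There are infinitely many primes $p$ which split completely in $k$ and have a prime divisor $\mathfrak{P}$ in $\Qb$ with the following property. For every $g \in G$ there is a point $\bar x_g$ of $\mathcal{X}$ modulo $\mathfrak{P}$, lying over a supersingular point of $\mathcal{Y}$, on which the $p^2$-power Frobenius acts as $g$.} \medskip

\noindent {\it Proof.} Write $G=\{g_0,\dots,g_{n-1}\}$. Choose an imaginary quadratic field $K$ whose discriminant is prime to that of $k$, and a prime $\ell$ which splits in $K$ and exceeds the constant of Proposition 2.2. Let $\mathcal{O}$ be an order of $K$ whose conductor $f$ is large and prime to $\ell\,\mathrm{disc}(k)$. Let $\mathfrak{l}$ be a prime ideal of $\mathcal{O}$ over $\ell$. Choose $\tau \in \mathfrak{l}^{2n}$ with $\mathcal{O}=\Z\tau+\Z$ and $\tau \in \mathbb{H}$. Then
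$$j_i=j(\tau/\ell^i)=j(\mathfrak{l}^i), \qquad 0 \le i<2n.$$

By Proposition 2.2, the polynomial $\prod_{i<2n}F(j(z/\ell^i),Y)$ is separable and has Galois group $G^{2n}$ over $\M$. Apply Corollary 3.6 and Lemma 4.1 to it. For large $f$, its specialization at $\tau$ has a splitting field of degree $n^{2n}$ over $(k'K)\ab$, for some number field $k' \supseteq k$. So the degree over $(kK)\ab$ is at least $n^{2n}$. The splitting field $L_i$ of $F(j_i,Y)$ has degree at most $n$ over $(kK)\ab$. Hence $L_0, \dots, L_{2n-1}$ are linearly disjoint over $(kK)\ab$, each of degree $n$. \medskip

Complex conjugation, followed by the automorphism $j(\mathfrak{a}) \mapsto j(\mathfrak{l}^{2n-1}\mathfrak{a})$ of the ring class field, takes $j_i$ to $j_{2n-1-i}$ and is nontrivial on $K$. The ring class field and $k$ have no ramified prime in common, so they are linearly disjoint. Thus this automorphism extends to an element $\psi_0 \in \Gal(\Qb/k)$. \medskip

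The restriction of $\psi_0$ to $\Q\ab$ is $[u,\Q]$ for some $u \in \hat\Z^\times$, and $u \equiv 1$ (mod $M$) because $\zeta_M \in k$. The restriction of $\psi_0^2$ to $K\ab$ is the transfer of this element, namely $[u,K]$. By Lemma 5.1, $\psi_0^2$ fixes the points of $Y(M)$ over the $j_i$. \medskip

For $0 \le i<n$, choose $x_i \in \mathcal{X}(\Qb)$ over $j_i$. Then $\psi_0x_i$ is rational over $L_{2n-1-i}$, while $\psi_0^2x_i$ lies in the orbit $Gx_i$. The group $\Gal(L_i/(kK)\ab)$ is transitive on this orbit. By linear disjointness there is an element $\rho \in \Gal(\Qb/(kK)\ab)$ which is trivial on $L_n, \dots, L_{2n-1}$ and satisfies $\rho\psi_0^2x_i=g_ix_i$ for all $i<n$. For $\psi=\rho\psi_0$ we get
$$\psi^2x_i=\rho\psi_0(\rho\psi_0x_i)=\rho\psi_0^2x_i=g_ix_i, \qquad 0 \le i<n.$$

By the Chebotarev theorem, there are infinitely many primes $p$ with a divisor $\mathfrak{P}$ whose Frobenius element agrees with $\psi$ on a finite normal extension of $\Q$ containing $kK$ and the coordinates of the $x_i$. These primes split completely in $k$ and are inert in $K$. For all but finitely many of them the $x_i$ are $\mathfrak{P}$-integral. The reductions of the $x_i$ are then the required points. $\square$ \bigskip

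Next we need the adelic form of Duke's theorem [8]. A hat denotes the finite adelic points of an algebra, and $\Nr$ is the reduced norm. \bigskip

\noindent {\bf Theorem B.} ([11, Thm. 4.6]; see also [3, \S 1.2]) {\it Let $\sB$ be a definite quaternion algebra over $\Q$, and put $\mathbf{G}=\sB^\times/\mathbb{G}_m$. Let $\mathbf{T}_n \subset \mathbf{G}$ be the tori given by quadratic subfields $K_n \subset \sB$, and let $g_n \in \mathbf{G}(\mathbb{A})$. Let $\mu_n$ be the natural probability measure on $\mathbf{T}_n(\Q)\backslash\mathbf{T}_n(\mathbb{A})g_n \subset \mathbf{G}(\Q)\backslash\mathbf{G}(\mathbb{A})$. If the discriminants of these toral sets tend to infinity, then every weak-$*$ limit of the $\mu_n$ is a probability measure which is invariant under the adelic elements of reduced norm $1$.} \bigskip

The discriminant of such a toral set is, up to bounded factors, the discriminant of an order of $K_n$. So the hypothesis holds whenever $|d_{K_n}| \to \infty$. \bigskip

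\noindent {\bf Lemma 5.3.} {\it Let $U' \subset \hat\sB^\times$ be a compact open subgroup. If $K \subset \sB$ and $|d_K|$ is large enough in terms of $\sB$ and $U'$, then $bg \in \sB^\times\hat K^\times gU'$ for all $b, g \in \hat\sB^\times$ with $\Nr(b)=1$.} \medskip

\noindent {\it Proof.} The set $S=\sB^\times\backslash\hat\sB^\times/\hat\Q^\times U'$ is finite. The reduced norm maps it to the finite group $Z=\hat\Q^\times/\Q_{>0}^\times\hat\Q^{\times 2}\Nr(U')$. Suppose there are counterexamples $(K_n,b_n,g_n)$ with $|d_{K_n}| \to \infty$. We may assume that the classes of $g_n$ and of $b_ng_n$ in $S$ are constant, and that $\mu_n$ tends to a limit $\mu$. \medskip

The image of $\mu_n$ in $Z$ is uniform on a coset containing $\Nr(g_n)$. So $\mu$ gives mass at least $1/|Z|$ to the fibre over $\Nr(g_n)$. Since $\Nr(\sB^\times)=\Q_{>0}^\times$, any point of this fibre can be moved into the class of $b_ng_n$ by an element of norm $1$. The fibre is compact and the class is open, so finitely many such translates of the class cover the fibre. By Theorem B, the class has positive $\mu$-measure. It then has positive $\mu_n$-measure for large $n$, which means that $b_ng_n \in \sB^\times\hat K_n^\times g_nU'$. This is a contradiction. $\square$ \bigskip

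\noindent {\bf Proposition 5.4.} {\it Fix a prime $\mathfrak{P}$ of $\Qb$ over $p \nmid M$. Suppose that $p$ does not split in $K$ and that $|d_K|$ is sufficiently large. If $y \in Y(M)$ has complex multiplication by any order of $K$, then every supersingular point of $Y(M)$ modulo $\mathfrak{P}$ is the reduction of a conjugate of $y$ over $kK$.} \medskip

\noindent {\it Proof.} We use the usual adelic description of the reduction map (compare [5], [6]). Fix a supersingular curve $E_0$ over $\bar{\mathbb{F}}_p$, and put $R=\mathrm{End}(E_0)$ and $\sB=R \otimes \Q$. Fix a basis for the prime-to-$p$ Tate module of $E_0$. Let $U \subset \hat R^\times$ be the subgroup of elements $\equiv 1$ (mod $M$). \medskip

Given a supersingular curve with a level $M$ structure, lift the level structure to a basis of the prime-to-$p$ Tate module. An isogeny to $E_0$ of degree prime to $p$ turns this basis into an element $g \in \hat\sB^\times$, with $g_p=1$. This identifies the set of such pairs with $\sB^\times\backslash\hat\sB^\times/U$. Two pairs have the same Weil pairing exactly when their reduced norms agree modulo $\Q_{>0}^\times\Nr(U)$. \medskip

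The reduction of $y$ is supersingular, and the isogeny to $E_0$ gives an embedding $K \subset \sB$ together with an element $g$. For $t \in \hat K^\times$, the conjugate of $y$ by $[t^{-1},K]$ reduces to the class of $tg$. When $t_p=1$ this is the main theorem of complex multiplication. The general case follows on multiplying $t$ by an element of $K^\times$ which makes $t_p$ close to $1$. \medskip

Any supersingular point of the connected curve $Y(M)$ is represented by $bg$, for some $b$ with $\Nr(b)=1$. Choose $M'$ with $k \cap \Q\ab \subseteq \Q(\zeta_{M'})$. Choose an open subgroup $U' \subseteq U$ whose reduced norms are $\equiv 1$ (mod $M'$). By Lemma 5.3 we can write $bg=\beta tgu$, with $\beta \in \sB^\times$, $t \in \hat K^\times$ and $u \in U'$. Taking norms gives $\Nr(t) \in \Q_{>0}^\times\Nr(U')$, so $[t^{-1},K]$ fixes $\zeta_{M'}$. \medskip

Since $|d_K|$ is large, $K \not\subseteq k$, and therefore $kK \cap K\ab=K(k \cap \Q\ab)$. Thus $[t^{-1},K]$ extends to an element of $\Gal(\Qb/kK)$. It takes $y$ to a point whose reduction is the class of $bg$. $\square$ \bigskip

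\noindent {\bf Proposition 5.5.} {\it Let $p$ be one of the primes of Proposition 5.2. If $p$ does not split in $K$ and $|d_K|$ is sufficiently large, then $F(j_0,Y)$ has no root in $(kK)\ab$, for any singular modulus $j_0$ belonging to $K$.} \medskip

\noindent {\it Proof.} Let $\varphi$ be an element of the decomposition group of $\mathfrak{P}$ over $K$ which lifts the local Artin symbol of the number $p$. Whether $p$ is inert or ramified in $K$, this element induces the $p^2$-power map on the residue field. It fixes $k$, since $p$ splits completely in $k$. For the same reason $p \equiv 1$ (mod $M$). The restriction of $\varphi$ to $K\ab$ is $[u,K]$, where $u \in \hat\Z^\times$ has component $1$ at $p$ and $p^{-1}$ elsewhere. So Lemma 5.1 applies to $\varphi$. \medskip

Let $x \in \mathcal{X}(\Qb)$ lie over $j_0$, and let $y$ be its image in $Y(M)$. Given $g \in G$, Proposition 5.4 provides an element $\sigma_g \in \Gal(\Qb/kK)$ for which $\sigma_gy$ reduces to the image of $\bar x_g$. Then $\sigma_gx$ is $\mathfrak{P}$-integral and reduces to a point of $G\bar x_g$. Since $\varphi$ fixes $\sigma_gy$, we have $\varphi\sigma_gx=g'\sigma_gx$ for some $g' \in G$. Reducing modulo $\mathfrak{P}$, and using that $G$ acts freely, we see that $g'$ is conjugate to $g$. Thus
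$$(\sigma_g^{-1}\varphi\sigma_g)\,x=g'x.$$

For $g=1$ this says that $\sigma_1^{-1}\varphi\sigma_1$ fixes $x$. Hence the automorphism
$$(\sigma_g^{-1}\varphi\sigma_g)(\sigma_1^{-1}\varphi\sigma_1)^{-1}$$
takes $x$ to $g'x$. It lies in the commutator subgroup of $\Gal(\Qb/kK)$, so it fixes $(kK)\ab$. Therefore $g' \in G_x$. We have shown that $G_x$ meets every conjugacy class of $G$, and Jordan's lemma gives $G_x=G$. Since $G$ fixes no root of $F(j,Y)$, the proposition follows. $\square$ \bigskip

\noindent {\bf Theorem 5.6.} {\it The set of all singular moduli has property {\rm (H)}.} \medskip

\noindent {\it Proof.} Let $F$ be non-modular and let $k$ be a number field, which we may enlarge as at the beginning of this section. Let $\Sigma$ be the set of $j_0$ for which $F(j_0,Y)$ has a root in $(kK)\ab$. By Corollary 3.6, each field $K$ contributes only finitely many elements to $\Sigma$. By Proposition 5.5, each of the infinitely many primes of Proposition 5.2 therefore splits in $K$ for all but finitely many $j_0 \in \Sigma$. Now Corollary 3.6 shows that $\Sigma$ has property (H). By the definition of $\Sigma$, this means that $\Sigma$ is finite. $\square$ \bigskip

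\noindent {\it Proof of Theorems 1 and 2.} Theorem 2 follows from Theorem 5.6 and Lemma 4.1. \medskip

For Theorem 1, choose a generator $\theta$ of $k(C)/k(J)$ which is integral over $\Z[J]$, and let $F$ be its minimal polynomial over $\Q(J)$. The values $\theta(P)$ show that $F(j_0,Y)$ has a root in $(kK)\ab$ for infinitely many $j_0$. By Theorem 5.6, $F(j,Y)$ has a root in $\M$, so it splits in $\M$. Hence $\Qb(C)$ embeds in some $\Qb\mathcal{F}_M$, with $J \mapsto j$. Its image is the fixed field of a group $\Gamma \supseteq \Gamma(M)$. \medskip

In the Corollary, the irreducible plane curve traced by $(j,g)$ has infinitely many algebraic points, so it is defined over a number field. By Theorem 1 a conjugate of $g$ over $\Qb(j)$ lies in $\M$, and then so does $g$. $\square$

\section{Fermat curves, class equations and Heegner points.}

Applying Theorem 2 to $Y^n-g$ gives the following statement about perfect powers. \bigskip

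\noindent {\bf Proposition 6.1.} {\it Let $g \in \M^\times$ and let $k$ be a number field. If $g(\tau)$ is an $n$-th power in $(kK)\ab$ for imaginary quadratic $\tau$ in infinitely many $\mathrm{SL}_2(\Z)$-orbits, then $g$ is an $n$-th power in $\M$.} \bigskip

For example, the zeros of $j(z)-a$ on $\mathbb{H}$ have order $3$ if $a=0$, order $2$ if $a=1728$, and order $1$ otherwise. So for $a \in \Qb$ and $n \ge 2$, the number $j_0-a$ is an $n$-th power in $(kK)\ab$ for only finitely many singular moduli, unless $(a,n)=(0,3)$ or $(1728,2)$. The two exceptions are given by Weber's functions $\gamma_2$ and $\gamma_3$. \bigskip

\noindent {\it Proof of Theorem 3.} a) If there were infinitely many such points, Theorem 1 would make the Fermat curve isomorphic to $X_\Gamma$, for a congruence subgroup of some index $\mu$ in $\mathrm{PSL}_2(\Z)$. By Abramovich's theorem [1, Thm. 0.1], the gonality of $X_\Gamma$ is at least $7\mu/800$. Its genus is at most $1+\mu/12$. The Fermat curve has genus $1+n(n-3)/2$ and gonality at most $n-1$. Thus $n-1 \ge \frac{21}{400}n(n-3)$, which fails for $n \ge 22$. \medskip

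b) If there are infinitely many such solutions, Proposition 6.1 shows that $\lambda$ and $1-\lambda$ are both $n$-th powers in $\M$. By a theorem of Klein (see [4, \S 1]), this happens exactly when $n \mid 8$. Conversely, the functions
$$\lambda^{1/8}=\sqrt{2}\,\frac{\eta(z/2)\eta(2z)^2}{\eta(z)^3}, \qquad (1-\lambda)^{1/8}=\frac{\eta(z/2)^2\eta(2z)}{\eta(z)^3}$$
lie in some $\mathcal{F}_M$, so their singular values lie in $K\ab$. \medskip

c) The case $a=n=3$ is [15, Thm. 3.4]. Conversely, Proposition 6.1 shows that $\mathfrak{f}-a$ must be an $n$-th power in $\M$. The function $\mathfrak{f}$ is a Hauptmodul for $\Gamma^0(9)$, which has no elliptic points. Its values at the cusps are $\infty$ and the cube roots of $27$ (see [15, (2.7a)]). If $a \neq 3$, then $\mathfrak{f}-a$ has a simple zero on $\mathbb{H}$, so it is not an $n$-th power. \medskip

If $a=3$, write $\mathfrak{f}-3=t^{-1}u^3$, where $t=q^{1/9}$ and $u=1-t-\cdots \in \Z[[t]]$. Suppose a prime $\ell$ divides the denominator of $3/n$. Then the coefficient of $t^m$ in $u^{3/n}$ has the same $\ell$-adic valuation as $\binom{3/n}{m}$, and this tends to $-\infty$. But an element of $\M$ which is holomorphic on $\mathbb{H}$ has bounded denominators. Hence $n=3$. $\square$ \bigskip

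Next let $H_D(x)$ be the class equation of discriminant $D$. \bigskip

\noindent {\bf Theorem 6.2.} {\it Let $R(x) \in \Q[x]$ be a non-constant polynomial for which $R(x)(R(x)-1728)$ has no multiple root. Then $H_D(R(x))$ is irreducible over $\Q$ for all but finitely many $D$.} \medskip

\noindent {\it Proof.} Let $\theta$ be a root of $R(Y)-j$. The field $\Qb(\theta) \cap \M$ is unramified over $\Qb(j)$ outside $j=0, 1728, \infty$, because it lies in $\M$. By hypothesis it is also unramified at $0$ and $1728$. So it equals $\Qb(j)$. As $\M$ is normal over $\Qb(j)$, the polynomial $R(Y)-j$ is irreducible over $\M$. By Theorem 2, $R(Y)-j_0$ is irreducible over $\Q(j_0)$ for all but finitely many $j_0$. This is equivalent to the assertion. $\square$ \bigskip

Finally we turn to Heegner points. Nekov\'a\v{r} and Schappacher [16] showed that only finitely many of them are torsion points, and Cornut [5] studied their divisibility in towers of ring class fields of a fixed field $K$. The following result holds for all fields and all conductors. \bigskip

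\noindent {\bf Theorem 6.3.} {\it Let $\Gamma$ be a congruence subgroup, and let $\pi: X_\Gamma \to E$ be a non-constant map to an elliptic curve, defined over $\Qb$. There is an integer $m_0 \ge 1$ with the following property. Let $n$ be prime to $m_0$, and let $k$ be a sufficiently large number field. Then for all imaginary quadratic $\tau$ outside finitely many $\mathrm{SL}_2(\Z)$-orbits, the $n^2$ solutions of $nP=\pi(\tau)$ on $E$ are conjugate over $(kK)\ab$.} \medskip

\noindent {\it Proof.} Write $E(\mathbb{C})=\mathbb{C}/\Lambda$ and lift $\pi$ to a map $u: \mathbb{H} \to \mathbb{C}$. Then $u(\gamma z)=u(z)+c(\gamma)$, where $c: \Gamma \to \Lambda$ is a homomorphism which has image of finite index and vanishes on parabolic elements. Let $\Gamma \supseteq \Gamma(N)$. By the theorem of Fricke and Wohlfahrt [20], for every $N'$ the group $\Gamma(N)$ is generated, up to sign, by $\Gamma(NN')$ and parabolic elements. So $c(\Gamma(NN'))=c(\Gamma(N))$. Let $m_0$ be the index of this group in $\Lambda$. \medskip

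If $n$ is prime to $m_0$, every group $\Gamma(NN')$ permutes transitively the $n^2$ maps $z \mapsto (u(z)+\omega)/n$ from $\mathbb{H}$ to $E$, where $\omega \in \Lambda/n\Lambda$. Choose a function $\theta$ which generates $\Qb(E)$ over $[n]^*\Qb(E)$. Its composites with these maps are the roots of a polynomial of degree $n^2$ which is irreducible over $\M$. Now apply Theorem 2. $\square$ \bigskip

As an example, take the points $P_d$ of [15], which correspond to the solutions $(\alpha,\beta)$ on the curve $E: Y^2-9Y=X^3-27$. They are values of one of two isomorphisms $X_{\Gamma'} \to E$, where $\Gamma'$ contains $\pm\Gamma(9)$ with index $9$. Here $c(\Gamma')=\Lambda$, so $m_0$ divides $9$. Hence for each prime $\ell \neq 3$, the point $P_d$ lies in $\ell E(K\ab)$ for only finitely many $d$.

\section{References}

\noindent [1] D. Abramovich, A linear lower bound on the gonality of modular curves, Internat. Math. Res. Notices 1996, no. 20, 1005-1011. \medskip

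\noindent [2] F. Amoroso and R. Dvornicich, A lower bound for the height in abelian extensions, J. Number Theory 80 (2000), 260-272. \medskip

\noindent [3] V. Blomer and F. Brumley, Simultaneous equidistribution of toric periods and fractional moments of $L$-functions, arXiv:2009.07093. \medskip

\noindent [4] F. Calegari, V. Dimitrov and Y. Tang, The unbounded denominators conjecture, J. Amer. Math. Soc. 38 (2025), 627-702. \medskip

\noindent [5] C. Cornut, Mazur's conjecture on higher Heegner points, Invent. Math. 148 (2002), 495-523. \medskip

\noindent [6] C. Cornut and D. Jetchev, Liftings of reduction maps for quaternion algebras, arXiv:1012.0725. \medskip

\noindent [7] E. Dobrowolski, On a question of Lehmer and the number of irreducible factors of a polynomial, Acta Arith. 34 (1979), 391-401. \medskip

\noindent [8] W. Duke, Hyperbolic distribution problems and half-integral weight Maass forms, Invent. Math. 92 (1988), 73-90. \medskip

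\noindent [9] R. Dvornicich and U. Zannier, Cyclotomic Diophantine problems (Hilbert irreducibility and invariant sets for polynomial maps), Duke Math. J. 139 (2007), 527-554. \medskip

\noindent [10] B. Edixhoven, Special points on the product of two modular curves, Compositio Math. 114 (1998), 315-328. \medskip

\noindent [11] M. Einsiedler, E. Lindenstrauss, P. Michel and A. Venkatesh, Distribution of periodic torus orbits and Duke's theorem for cubic fields, Ann. of Math. 173 (2011), 815-885. \medskip

\noindent [12] Y. Ihara, On modular curves over finite fields, in {\it Discrete Subgroups of Lie Groups and Applications to Moduli}, Oxford University Press, 1975, pp. 161-202. \medskip

\noindent [13] S. Lang, {\it Elliptic Functions}, 2nd edition, Graduate Texts in Mathematics, vol. 112, Springer, New York, 1987. \medskip

\noindent [14] R. Lynch and P. Morton, The quartic Fermat equation in Hilbert class fields of imaginary quadratic fields, Int. J. Number Theory 11 (2015), 1961-2017. \medskip

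\noindent [15] P. Morton, Solutions of the cubic Fermat equation in ring class fields of imaginary quadratic fields (as periodic points of a 3-adic algebraic function), Int. J. Number Theory 12 (2016), 853-902. \medskip

\noindent [16] J. Nekov\'a\v{r} and N. Schappacher, On the asymptotic behaviour of Heegner points, Turkish J. Math. 23 (1999), 549-556. \medskip

\noindent [17] G. Shimura, {\it Introduction to the Arithmetic Theory of Automorphic Functions}, Princeton University Press, 1971. \medskip

\noindent [18] C. L. Siegel, \"Uber die Classenzahl quadratischer Zahlk\"orper, Acta Arith. 1 (1935), 83-86. \medskip

\noindent [19] V. Vatsal, Uniform distribution of Heegner points, Invent. Math. 148 (2002), 1-46. \medskip

\noindent [20] K. Wohlfahrt, An extension of F. Klein's level concept, Illinois J. Math. 8 (1964), 529-535. \medskip

\noindent [21] U. Zannier, Hilbert irreducibility above algebraic groups, Duke Math. J. 153 (2010), 397-425.

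\end{document}
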